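\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CX}{\mathcal X}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Kb}{\overline K}
\newcommand{\kb}{\overline k}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\Kp}{K^{p^{-\infty}}}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
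\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Integral division points on abelian varieties]{Integral division points on abelian varieties over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over global function fields, we prove the conjecture of Grant and Ih on integral division points for every abelian variety with no isotrivial factors, and Ih's conjecture on integral torsion points for every abelian variety. Division by the characteristic is allowed throughout. As a consequence, the complement of an ample divisor in an abelian variety with no isotrivial factors has only finitely many integral points over the maximal purely inseparable extension, even when the group of points over that extension is not finitely generated.
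\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be the function field of a curve over a finite field $k$ of characteristic $p$, and let $A$ be an abelian variety over $K$. A {\em division group} in $A(\Kb)$ is the group of all points having a nonzero multiple in a given finitely generated subgroup. Hrushovski's proof of the Mordell-Lang conjecture~\cite{Hr} allows division only by integers prime to $p$, and division by $p$ brings in inseparable points. Scanlon asked whether $A(\Kp)$ is finitely generated when $A$ has no isotrivial factors; by~\cite{GM}, this would remove the difficulty for such $A$. The answer is often positive~\cite{Ro20}, but Helm~\cite{He} found a counterexample, and Ambrosi~\cite{Am} determined exactly when finite generation fails. General theorems on division groups must therefore be proved without it.

The Mordell-Lang conjecture has a counterpart for integral points. Faltings~\cite{Fa} showed that over a number field, the complement of an ample divisor $D$ in $A$ has finitely many integral points. Ih conjectured that the integral {\em torsion} points, of unrestricted degree, are not Zariski dense unless $D$ is a union of torsion cosets, and Grant and Ih~\cite{GI} extended the conjecture to all division groups. Over number fields these conjectures are known for elliptic curves~\cite{BIR,GI} and open in general. In characteristic $p$, Voloch~\cite{Vo} proved the analogue of Faltings' theorem for $K$-rational points on sufficiently general ordinary abelian varieties. Petsche~\cite{Pe} proved Ih's conjecture for elliptic curves, and de Jong, Looper and Shokrieh~\cite{dJLS} recently proved it in any dimension for torsion points of order prime to $p$.

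Here we treat division groups of any rank, with no restriction at $p$. Call a division group $\Gamma$ {\em admissible} if every homomorphism from $A_{\Kb}$ to an abelian variety defined over $\kb$ maps $\Gamma$ to torsion points. Thus {\em every} division group is admissible if $A$ has no isotrivial factors, and the full torsion subgroup is admissible for {\em every} $A$. Call an irreducible closed subvariety of $A_{\Kb}$ {\em special} if its torsion points are Zariski dense. If $A$ has no isotrivial factors, this means that it is a torsion translate of an abelian subvariety. Finally, fix a projective model of $A$. Given an effective divisor $D$ and a finite set $S$ of places, a point of $A(\Kb)$ is {\em $(D,S)$-integral} if its closure in the model meets the closure of $D$ only above $S$.

\begin{thm} \label{thm:main}
Let $\Gamma$ be an admissible division group, $D$ a nonzero effective divisor on $A$, and $S$ a finite set of places of $K$. If the $(D,S)$-integral points of $\Gamma$ are Zariski dense in $A$, then there is a point $y \in \Gamma$ such that every irreducible component of $D_{\Kb} - y$ is special.
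\end{thm}

The converse holds for large $S$ (Remark~\ref{rem:sharp}). Most of the work lies in an approximation theorem. Write $\hh$ for a N\'eron-Tate height, and $\lambda_{Z,v}(P) \in [0,\infty]$ for minus the logarithm of the $v$-adic distance from $P$ to $Z$. For a function $f$ on $A(\Kb)$, put $f^+ = \max(f,0)$, and let $f[P]$ be the mean of $f$ over the Galois orbit of $P$.

\begin{thm} \label{thm:approx}
Let $\Gamma$ be an admissible division group, $Z$ a closed subscheme of $A$, and $v$ a place of $K$.
\begin{enumerate}
\item[(a)] There are finitely many translates $Y_i \subseteq Z_{\Kb}$ of special subvarieties, and a constant $c$, such that
$$\lambda_{Z,v}(P) \leq c\Big(1 + \sum_i \lambda_{Y_i,v}(P)\Big) \quad \text{for all } P \in \Gamma.$$
\item[(b)] For every $\epsilon > 0$ there is a constant $M$ such that
$$(\lambda_{Z,v} - M)^+[P] \leq \epsilon\,\big(1 + \hh(P)\big) \quad \text{for all } P \in \Gamma \text{ not in } Z.$$
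\end{enumerate}
\end{thm}

Applied to points of $Z$, part (a) gives the full Mordell-Lang statement for $\Gamma$. Inequalities of this kind were proved for finitely generated groups in~\cite[\S 6]{Hr}, and for prime-to-$p$ torsion in~\cite{dJLS}. Part (b) extends Faltings' approximation theorem to points of unbounded degree. For the field in Scanlon's question we obtain:

\begin{cor} \label{cor:perfect}
If $A$ has no isotrivial factors and $D$ is ample, then $A(\Kp)$ contains only finitely many $(D,S)$-integral points.
\end{cor}
\begin{proof}
The group $A(\Kp)$ lies in the division group of $A(K)$. If there are infinitely many integral points, Theorem~\ref{thm:approx}(a) shows that they are dense in some translate of a nonzero abelian subvariety. After enlarging $K$ and $S$ and translating, we may assume that this is $A$. By Theorem~\ref{thm:main} the components of $D$ are translates of abelian subvarieties $B_i$, which we may take to be defined over $K$. As $D$ is ample, $A \to \prod A/B_i$ has finite kernel. The $A/B_i$ are non-isotrivial elliptic curves, so $A(\Kp)$ is finitely generated by~\cite{Gh}. On an integral point $P$, the height attached to $D$ is $\sum_{v \in S} \lambda_{D,v}[P]$. Hence $\hh(P)$ is bounded, by Theorem~\ref{thm:approx}(b), and there are finitely many such $P$.
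\end{proof}

Theorem~\ref{thm:approx}(b) is false without admissibility, as one sees from the Frobenius iterates of a point near the origin of a constant elliptic curve. We do not know whether admissibility can be dropped from Theorem~\ref{thm:main}.

The main new step concerns inseparable points. We expand such a point in a Taylor series, and show that a sequence of increasingly inseparable points of $\Gamma$ yields, in the limit, a formal arc whose Zariski closure is an abelian subvariety. Formal groups were applied to the Mordell-Lang problem in a different way by Ziegler~\cite{Zi}. Combined with a theorem of R\"ossler, this step gives Theorem~\ref{thm:approx}(a). Part (b) then reduces to the case where $Z$ is the origin, which we treat by Weil restriction and Kummer theory. The passage to Theorem~\ref{thm:main}, through the Bogomolov conjecture, follows the strategy of~\cite{BIR,dJLS}.

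\section{Local heights and special subvarieties} \label{sec:background}

Write $K = k(C)$ with $C$ smooth, projective and geometrically connected, and put $G_K = \Aut(\Kb/K)$. For each place $v$ we fix an extension of $\deg(v)\ord_v$ to $\Kb$, also written $v$. An abelian variety is {\em isotrivial} if it is isogenous over $\Kb$ to one defined over $\kb$. A {\em model} of $A$ is an integral projective $C$-scheme with generic fiber $A$.

Let $\CZ$ be the closure of $Z$ in a model. Then $\lambda_{Z,v}(P)$ is the minimum of $v(f(P))$, as $f$ runs over local generators of the ideal of $\CZ$ at the reduction of $P$. It is infinite exactly when $P \in Z$. Subschemes of $A_{\Kb}$ are handled by extending $K$. Up to bounded functions, which vanish for all but finitely many $v$, these local heights are independent of the model, monotone in $Z$, and compatible with inverse images. If $Z$ is set-theoretically contained in $\bigcup Z_i$, then $\lambda_{Z,v} \leq c(1+\sum \lambda_{Z_i,v})$ for some $c$. See~\cite{Si} for these facts.

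It suffices to prove both theorems after a finite extension of $K$. (For Theorem~\ref{thm:approx}(b), first enlarge $\Gamma$ so that it is $G_K$-stable, and then split each orbit into orbits of the smaller Galois group.) We may also pull everything back by an isogeny. We therefore assume from now on that $A$ is semistable and that
$$A = A_0 \times A_1, \qquad \Gamma = A_0(\kb) \times \Gamma_1,$$
where $A_0$ is defined over $k$, $A_1$ has no isotrivial factors, and $\Gamma_1$ is the division group of a subgroup of $A_1(K)$. Abelian subvarieties of $A$ are products, so this shape passes to quotients by them. For $P \in \Gamma$ and $\sigma \in G_K$, the point $\sigma P - P$ is torsion. Finitely generated subgroups of $\Gamma$ need a bounded number of generators, so every subquotient of a power of $\Gamma$ that has finite exponent is finite.

We use two theorems on torsion points. The first is the geometric Bogomolov conjecture, which contains the Manin-Mumford conjecture.

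\begin{thm}[{Xie-Yuan~\cite[Theorem 1.1]{XY}}] \label{thm:XY}
For an irreducible closed subvariety $X$ of $A_{\Kb}$, the following are equivalent: $X$ is special; for every $\delta > 0$ the points of height less than $\delta$ are dense in $X$; and $X = X_0 \times (\xi + B)$, with $X_0$ defined over $\kb$, $\xi$ torsion, and $B$ an abelian subvariety of $A_1$.
\end{thm}

We call $X$ {\em weakly special} if $X = X_0 \times (y+B)$ with $X_0$ and $B$ as above and $y \in A_1(\Kb)$ arbitrary.

\begin{thm}[{R\"ossler~\cite[Theorem 4.1]{Ro13}}] \label{thm:Ro}
Let $\OO_w$ be the completed local ring of $C$ at a place $w$, and let $\kb[[u]]$ be its completed strict henselization. Put $R_m = \kb[u]/u^{m+1}$. Let $\CX$ be a closed integral subscheme of an abelian scheme $\CA$ over $\OO_w$. Suppose that for every $m$, every point of $\CX(\kb)$ lifts to $\CX(R_m) \cap p^m\CA(R_m)$. Then torsion points are dense in the geometric generic fiber of $\CX$.
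\end{thm}

\section{Formal arcs} \label{sec:arcs}

In this section $A$ has no isotrivial factors, $k'$ is an algebraically closed field containing $\kb$, and $K' = k'(C)$. We identify connected $p$-divisible groups with formal groups of finite height, and write $\hat A$ for the formal group of $A$. An {\em arc} of a formal group over $k'$ is a $k'[[u]]$-valued point vanishing at $u = 0$. The following consequence of de Jong's theorems is surely known to experts.

\begin{lemma} \label{lem:constant}
Let $H$ be a $p$-divisible group over $k'$ and $K''$ a finite extension of $K'$. Then every homomorphism $H \to A[p^\infty]$ over $K''$ is zero.
\end{lemma}
\begin{proof}
Suppose not. By the Dieudonn\'e-Manin classification we may assume that $H$ is simple and defined over $\kb$. Homomorphisms of $p$-divisible groups do not change under extensions of algebraically closed fields, so ours is defined over $\Kb \cap K''$, which is finite over $\kb K$. Enlarging $K$, we may assume that it is defined over $\kb K$, and that $A$ has good reduction $B$ at a point $w \in C(k)$.

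By~\cite[Corollary 1.2]{dJ}, homomorphisms over $\kb K$ extend over the local ring at $w$. By rigidity they are determined by their reductions. So $H$ is an isogeny factor of $B[p^\infty]_{\kb}$, and
$$I = \Hom_{\kb K}(B[p^\infty],A[p^\infty]) \otimes \QQ$$
is a nonzero right ideal of the semisimple algebra $E = \End_{\kb}(B[p^\infty]) \otimes \QQ$. Thus $I$ has a left identity $e$. The Frobenius of $\Gal(\kb K/K)$ preserves $I$, and acts on $E$ as conjugation by the Frobenius endomorphism of $B$. This operator is semisimple, so the projection of $e$ to its fixed space is an affine combination of conjugates of $e$. The projection is then again a left identity of $I$, and in particular nonzero. A multiple of it descends to a nonzero map $B[p^\infty] \to A[p^\infty]$ over $K$. But
$$\Hom_K(B[p^\infty],A[p^\infty]) = \Hom(B_K,A) \otimes \ZZ_p$$
by~\cite[Theorem 2.6]{dJ}, and the right side is zero.
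\end{proof}

The Taylor expansion in the next proof is modeled on Chai's rigidity argument~\cite{Ch}.

\begin{prop} \label{prop:arc}
Let $H$ be a connected $p$-divisible group over $\FF_p$, let $\iota: H \to \hat A$ be a homomorphism over $\overline{K'}$, and let $\eta$ be an arc of $H$ over $k'$. Then the Zariski closure $X$ of $\iota(\eta)$ in $A_{\overline{K'}}$ is an abelian subvariety.
\end{prop}
\begin{proof}
The variety $X$ is integral and contains $0$. Let $\pi: A_{\overline{K'}} \to A'$ be the quotient by its scheme-theoretic stabilizer. Put $\phi = \pi\iota$ and $\alpha = \phi(\eta)$. The Zariski closure of $\alpha$ is $X' = \pi(X)$, which has trivial stabilizer, and $X = \pi^{-1}X'$. It suffices to show that $\alpha = 0$.

Let $I$ be the ideal of $X'$ in the local ring of $A'$ at $0$. Let $V_N$ be the space of invariant derivations $\partial \in \Lie A'$ such that
$$(\partial f)(\alpha) \equiv 0 \pmod{u^{p^N}} \quad \text{for all } f \in I.$$
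An element of $\bigcap_N V_N$ preserves $I$, and hence the ideal sheaf of the integral scheme $X'$. It thus lies in the Lie algebra of the stabilizer, which is zero. The $V_N$ decrease and have finite dimension, so we can fix $N$ with $V_N = 0$.

Choose formal coordinates $x_i$ on $H$ over $\FF_p$. Let $K''$ be a finite extension of $K'$ over which $A'$, $X'$, formal coordinates on $A'$, and a homomorphism $A' \to A$ with finite kernel are defined. We also require $K''$ to contain the finitely many coefficients of $\phi$ modulo $(x_i^{p^N})$. Put $R = \overline{K'} \otimes_{K''} \overline{K'}$, and let $\phi_1,\phi_2: H_R \to \hat A'_R$ be the two base changes of $\phi$. Their difference kills the kernel of the $N$th power of Frobenius, so factors through that power. Hence the coordinates of $z = (\phi_2 - \phi_1)(\eta)$ are power series in $u^{p^N}$.

We claim that $z = 0$. Otherwise let $(z_i)_i\,u^{rp^N}$ be its leading term, where $r \geq 1$. Let $\partial_i$ be the invariant derivations dual to the coordinates on $A'$. If $f \in I$ is defined over $K''$, it vanishes on both $\phi_1(\eta)$ and $\phi_2(\eta) = \phi_1(\eta) + z$. Expanding to first order in $z$ gives
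$$\sum_i z_i\, (\partial_i f)(\phi_1(\eta))\, u^{rp^N} \equiv 0 \pmod{u^{(r+1)p^N}}.$$
Choose a functional $\mu: R \to \overline{K'}$ that is linear over the first factor and does not kill every $z_i$. Then $\sum \mu(z_i)\partial_i$ is a nonzero element of $V_N$. This contradiction proves the claim.

For a local Artin $k'$-algebra $T$, consider the points of $H(T)$ on which $\phi_1$ and $\phi_2$ agree in $\hat A'(T \otimes_{k'} R)$. Expanding the equations in a $k'$-basis of $R$, we see that these points form a closed formal subgroup of $H_{k'}$. As $k'$ is perfect, its reduced subscheme $H'$ is a smooth formal subgroup, hence $p$-divisible. By the claim, $H'$ contains $\eta$. The restriction of $\phi$ to $H'$ descends to $K''$, so it is zero by Lemma~\ref{lem:constant}. Thus $\alpha = 0$.
\end{proof}

\section{Limits of division points} \label{sec:limits}

We return to $A = A_0 \times A_1$ and fix a place $v$, with uniformizer $t$. Let $W \subset G_K$ be the wild inertia group at $v$. There is a unique $\kb$-algebra map $\tau: \Ks \to \Ks[[u]]$ that is the identity modulo $u$ and sends $t$ to $t(1+u)$. Put $K_e = (\Ks)^{1/p^e}$. For $a \in K_e$, let $\tau_e(a) \in K_e[[u]]$ be obtained from $\tau(a^{p^e})$ by taking $p^e$th roots of the coefficients. The ring homomorphisms $\tau_e$ have the following properties.
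\begin{enumerate}
\item[(T1)] If $a \in K_e$, then $\tau_{e+1}(a)$ is $\tau_e(a)$ with $u$ replaced by $u^p$. In particular $\tau_e$ is $K$-linear modulo $u^{p^e}$.
\item[(T2)] The linear term of $\tau_e(a)$ vanishes exactly when $a \in K_e^p$.
\item[(T3)] If $W$ fixes $a$, every coefficient of $\tau_e(a)$ has valuation at least $v(a)$.
\end{enumerate}
For (T3), note that an element of $\Ks$ fixed by $W$ has a Puiseux expansion $\sum a_r t^r$ with exponents in $\ZZ_{(p)}$. By uniqueness, $\tau$ sends it to $\sum a_r t^r(1+u)^r$.

For $P \in \Gamma$, let $e(P)$ be the least $e \geq 0$ with $P \in A(K_e)$. With $e = e(P)$, put
$$\gamma_P = \tau_e(P) - P \in \hat A_1\big(\Kb[u]/u^{p^e}\big).$$
There is no $A_0$-component because $\tau_e$ fixes $\kb$. By Dieudonn\'e-Manin we can fix an isogeny $j: \hat A_1 \to H$ over $\Kb$, where $H$ is defined over $\FF_p$. In formal coordinates on $H$ over $\FF_p$, write
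$$j(\gamma_P) = \sum_{0 < i < p^{e(P)}} a_i(P)\,u^i.$$

\begin{lemma} \label{lem:finite}
For each $i$, the vector $a_i(P)^{p^{e(P)}}$ (with powers taken coordinatewise) assumes only finitely many values, as $P$ runs over the points of $\Gamma$ with $p^{e(P)} > i$. Moreover, there is an $i_0$ such that if $p^{e(P)} > i_0$, then $a_i(P) \neq 0$ for some $i \leq i_0$.
\end{lemma}
\begin{proof}
Embed $\Kb[u]/u^{p^e}$ in $R = \Kb[z^{1/p^\infty}]/(z)$ by $u \mapsto z^{1/p^e}$. By (T1), the map $P \mapsto j(\gamma_P)$ becomes a homomorphism from $\Gamma$ to the $p$-power torsion group $H(R)$. Let $F$ be the Frobenius endomorphism of $H$, which raises coordinates to the $p$th power. Let $\Delta$ be the $\ZZ_p[F]$-module generated by the image of $\Gamma$. Since $F$ is integral over $\ZZ_p$, the group $\Delta$ is a quotient of a power of $\Gamma$. So $\Delta[p^c]$ is finite for each $c$. If $e = e(P) \geq c$, the element
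$$F^{e-c} j(\gamma_P) = \sum_{0 < i < p^c} a_i(P)^{p^{e-c}} z^{i/p^c}$$
is killed by $F^c$, hence by $p^c$. It therefore lies in $\Delta[p^c]$, which gives the first assertion.

For the second, choose $i_0 \geq 1$ such that the $i_0$th power of the maximal ideal of $\hat A_1$ lies in the ideal generated by the coordinates of $j$. By (T2), some coordinate of $\gamma_P$ has order exactly one in $u$. So some coordinate of $j(\gamma_P)$ has order at most $i_0$.
\end{proof}

We pass to the limit by a device used for the Tate-Voloch conjecture in~\cite{Sc,Co,dJLS}. Fix a nonprincipal ultrafilter on the positive integers. In this section, limits and the phrase ``almost all $n$'' refer to it. Fix also real numbers $\ell_n \geq 1$. In the ultrapower of $\Kb$, the sequences $(a_n)$ with $v(a_n)/\ell_n$ bounded below form a valuation ring. Its maximal ideal is given by the condition $v(a_n)/\ell_n \to \infty$. Its residue field $\Omega$ is algebraically closed and contains $\Kb$. Since $A$ is projective, a sequence $P_n \in A(\Kb)$ has a {\em limit} $x \in A(\Omega)$, and
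\begin{equation} \label{eq:limit}
x \in Z(\Omega) \iff \lambda_{Z,v}(P_n)/\ell_n \to \infty.
\end{equation}

Suppose that $P_n \in A(K_{e_n})$ is fixed by $W$. Choose a standard affine chart of projective space in which almost all $P_n$ have integral coordinates. By (T3), the series $\tau_{e_n}(P_n)$ then have a coefficientwise limit with entries in $\Omega[[u]]$. Moreover, if a polynomial $f$ over $K$ vanishes at $x$, then $\tau_{e_n}(f(P_n))$ has limit zero, again by (T3).

\begin{lemma} \label{lem:insep}
Let $P_n \in \Gamma$ be fixed by $W$, with $e(P_n) \to \infty$. Suppose that the limit $x$ lies on a closed subvariety $Z$ defined over $K$. Then $x + B \subseteq Z_\Omega$ for some nonzero abelian subvariety $B$ of $A_{\Kb}$.
\end{lemma}
\begin{proof}
Put $e_n = e(P_n)$. By (T1) and the preceding remarks, the limit of the $\tau_{e_n}(P_n)$ is a point of $Z(\Omega[[u]])$. It equals $x + \gamma$, where $\gamma$ is the limit of the $\gamma_{P_n}$.

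The map $a \mapsto (a^{1/p^{e_n}})_n$ is a field embedding $\theta: \Kb \to \Omega$. Its image $k'$ is algebraically closed. The elements $t$ and $\theta(t)$ are algebraically independent over $\kb$, since any finite set of monomials $t^{a + b/p^{e_n}}$ has distinct and bounded valuations for almost all $n$. Thus $k'K = k'(C)$.

By Lemma~\ref{lem:finite}, for each $i$ the vector $a_i(P_n)^{p^{e_n}}$ is the same for almost all $n$, and for some $i$ it is nonzero. So $\eta = j(\gamma)$ is a nonzero arc of $H$ over $k'$. Choose $\iota: H \to \hat A_1$ with $\iota j = p^c$. By Proposition~\ref{prop:arc}, the Zariski closure of $p^c\gamma = \iota(\eta)$ is an abelian subvariety $B$. This remains the closure over $\Omega$, and like every abelian subvariety it is defined over $\Kb$. The closure of $\gamma$ is irreducible, contains $0$, and is mapped onto $B$ by $p^c$, so it also equals $B$. As $\gamma \neq 0$, we have $B \neq 0$.
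\end{proof}

\begin{prop} \label{prop:limit}
Let $x$ be the limit of a sequence $P_n \in \Gamma$. Then the smallest closed subvariety $Z$ of $A_{\Kb}$ containing $x$ is weakly special.
\end{prop}
\begin{proof}
Dividing by an abelian subvariety, we may assume that $Z$ has finite stabilizer. We may also assume that $Z$ and the points of $A(\Kb)[p^2]$ are defined over $K$.

We first remove wild ramification, by an argument of Boxall~\cite{Bo}. Choose $r \geq 1$ such that no point of exact order $p^r$ stabilizes $Z$. By semistability, the pro-$p$ group $W$ acts trivially on prime-to-$p$ torsion. So for $\sigma \in W$, the point $\sigma P_n - P_n$ has $p$-power order. We have
$$\sigma^p P_n - P_n = (1 + \sigma + \dots + \sigma^{p-1})(\sigma P_n - P_n).$$
Since $\sigma \equiv 1$ modulo $p^2$ on $A(\Kb)[p^\infty]$, the operator on the right is $p$ times an automorphism. Hence if $W$ does not fix $p^rP_n$, there is a $\sigma_n \in W$ for which $\sigma_n P_n - P_n$ has exact order $p^r$. Suppose this happens for almost all $n$. Then this point is the same point $\xi$ for almost all $n$. As $W$ preserves $\lambda_{Z,v}$, we get $x + \xi \in Z$ from~\eqref{eq:limit}. But then $Z + \xi = Z$, a contradiction.

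The variety $p^rZ$ has finite stabilizer, and if it is weakly special then so is $Z$. Replacing $P_n$ by $p^rP_n$, we may thus assume that $W$ fixes $P_n$. If $e(P_n) \to \infty$, Lemma~\ref{lem:insep} gives $x + B \subseteq Z_\Omega$. Then $Z + B = Z$, because $x$ is generic in $Z$, and this is impossible. So $e(P_n)$ has a single value $e$ for almost all $n$. Replacing $K$ and $t$ by $K^{1/p^e}$ and $t^{1/p^e}$, we may assume that $P_n$ lies in $\Lambda = \Gamma \cap A(\Ks)^W$.

The group $\Lambda/p\Lambda$ is finite and is generated by points of $A_1$. Adjoin these points to $K$, leaving $t$ and $\tau$ unchanged. Then $P_n \in Q_n + p^n\Lambda$ for some $Q_n \in A_1(K)$. Choose a nonempty affine open $U \subset C$ on which $t$ is a unit and an \'etale coordinate, and over which $A$ extends to an abelian scheme $\CA$. Let $\CZ$ be the closure of $Z$, and fix a closed point $w \in U$. Let $Q$ be the limit of the $Q_n$ in the compact group $A_1(K_w)$. We will apply Theorem~\ref{thm:Ro} to $\CZ_{\OO_w} - Q$, as in~\cite[\S 3]{Ro13}.

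Fix $m$. There is a $Q' \in A_1(K)$ congruent to $Q_n$ modulo $p^mA_1(K)$ for almost all $n$, and $Q - Q' \in p^m\CA(\OO_w)$ by compactness. For an $\OO(U)$-algebra $T$, regard $T[u]/u^{m+1}$ as an $\OO(U)$-algebra through $\tau$. A point $y \in \CA(T)$ lifts to some $\tilde y \in \CA(T[u]/u^{m+1})$, and $p^m\tilde y$ does not depend on the lift. The condition
$$Q' + p^m \tilde y \in \CZ\big(T[u]/u^{m+1}\big)$$
therefore defines a closed subscheme $\mathcal Y$ of $\CA$. For almost all $n$ we can write $P_n = Q' + p^m y_n$ with $y_n \in A(\Ks)^W$. The limit of the $\tau(y_n)$ provides a lift showing that the limit of the $y_n$ lies in $\mathcal Y(\Omega)$. So the closed set $Q' + p^m\mathcal Y$ contains $x$, and hence all of $\CZ$. Now take $T = \kb$, lying over $w$. Then $T[u]/u^{m+1}$ is the ring $R_m$ of Theorem~\ref{thm:Ro}. Thus every $\kb$-point of $\CZ$ over $w$ lifts to $\CZ(R_m) \cap (Q + p^m\CA(R_m))$.

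By Theorem~\ref{thm:Ro}, torsion points are dense in $Z - Q$. So $Z - Q$ is the base change of a special subvariety $Y$ of $A_{\Kb}$. The $\Kb$-variety of points $y \in A_1$ with $Z - y = Y$ contains $Q$, and therefore has a $\Kb$-point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}(a)]
We prove it with the $Y_i$ weakly special. As $\Kb$ is countable, we can list the weakly special subvarieties of $Z_{\Kb}$ as $Y_1,Y_2,\dots$. If the assertion fails, there are $P_n \in \Gamma$ with
$$\lambda_{Z,v}(P_n) > n\ell_n, \qquad \text{where } \ell_n = 1 + \sum_{i \leq n} \lambda_{Y_i,v}(P_n) < \infty.$$
Form $\Omega$ using these $\ell_n$. By~\eqref{eq:limit}, the limit of the $P_n$ lies on $Z$ but on no $Y_i$. This contradicts Proposition~\ref{prop:limit}.
\end{proof}

\section{Division points near the origin} \label{sec:origin}

Until the last proof of this section, $A$ is geometrically simple, semistable and not isotrivial, of dimension $g$, and $\Gamma$ is the division group of $A(K)$. Let $L$ be the symmetric ample line bundle defining $\hh$, and $d(P)$ the size of the Galois orbit of $P$. Choose coordinates $x_i$ on the formal group of the N\'eron model at $v$. Put $\lambda(P) = \min_i v(x_i(P))$ if $P$ lies in this formal group, and $\lambda(P) = 0$ otherwise. Up to a bounded function, $\lambda$ is $\lambda_{\{0\},v}$. For $M > 0$, the set $U_M = \{P \in A(\Kb) : \lambda(P) \geq M\}$ is a group.

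\begin{lemma} \label{lem:near}
There are $M$ and $e$ such that $U_M$ is torsion-free and $\Gamma \cap U_M \subseteq A(K_v^{1/p^e})$, with $e(P) \leq e$ on $\Gamma \cap U_M$.
\end{lemma}
\begin{proof}
The formal group has no prime-to-$p$ torsion and finitely many points of order $p$. So $U_M$ is torsion-free for large $M$. If $P \in \Gamma \cap U_M$ and $\sigma$ lies in the decomposition group at $v$, then $\sigma P - P$ is a torsion point of $U_M$, hence zero. Thus $P$ is defined over the perfect closure of the henselization of $K$, and it remains to bound $e(P)$. If this were impossible for every $M$, we would find $P_n$ with $\lambda(P_n) \to \infty$ and $e(P_n) \to \infty$. This contradicts Lemma~\ref{lem:insep}, with $\ell_n = 1$ and $Z = \{0\}$.
\end{proof}

The next lemma follows Voloch's method~\cite{Vo} of lifting through an isogeny before applying the Liouville inequality. We obtain the isogeny from a Weil restriction, so that no hypothesis on the $p$-rank is needed.

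\begin{lemma} \label{lem:rational}
For every $\epsilon > 0$, all but finitely many $Q \in A(K)$ satisfy $\lambda(Q) \leq \epsilon\,\hh(Q)$.
\end{lemma}
\begin{proof}
For a power $q$ of $p$, let $J_q = \Res_{K/K^q} A$. Since $K \otimes_{K^q} K \cong K[u]/u^q$, the projection $(J_q)_K \to A$ is surjective with kernel killed by $q$. So $B_q = qJ_q$ is an abelian variety over $K^q$, it contains every abelian subvariety of $J_q$, and the projection induces an isogeny $\psi_q: (B_q)_K \to A$.

The degrees of the $\psi_q$ are unbounded. Indeed, $\psi_{q'}$ factors through $\psi_q$ for $q' \geq q$. If the degrees were bounded, there would be a $q$ with $(B_{q'})_K \cong (B_q)_K$ for all $q' \geq q$. Homomorphisms of abelian varieties descend through purely inseparable extensions, so a polarization of $(B_q)_K$ descends to each $B_{q'}$. The resulting point of the coarse moduli space would be rational over $\bigcap K^{q'} = k$, and $A$ would be isotrivial.

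Given an integer $r$, choose $q$ with $\deg\psi_q > r^g$. Then $h^0(\psi_q^*L) > r^g$, so some divisor $E \in |\psi_q^*L|$ has multiplicity at least $r$ at the origin. The subgroup $B_q(K^q)$ of $J_q(K^q) = A(K)$ is $v$-adically closed. It contains $qA(K)$, so has finite index, and is therefore open. Hence if $\lambda(Q)$ is large, $Q$ corresponds to a point $Q' \in B_q(K^q)$ with $\psi_q(Q') = Q$.

Take affine coordinates on $A$ centered at the origin. The corresponding coordinates of $Q'$ are the $a_i \in K^q$ obtained by writing each coordinate of $Q$ as $\sum_{i<q} a_i t^i$. The nonzero terms of this sum have distinct valuations, so $\lambda_{\{0\},v}(Q') \geq \lambda(Q) - O(1)$. For $Q' \notin E$ we get
$$r\lambda(Q) \leq \lambda_{E,v}(Q') + O(1) \leq \hh(Q) + O(1).$$
As $A$ is simple, $\psi_q(E) \cap A(K)$ is finite, by~\cite{Hr} or Theorem~\ref{thm:approx}(a). Since $A(K)$ has finitely many points of bounded height, any $r > 1/\epsilon$ gives the lemma.
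\end{proof}

To pass from $A(K)$ to $\Gamma$ we need a lower bound for Galois orbits.

\begin{lemma} \label{lem:cyclic}
The finite cyclic $G_K$-stable subgroups $\Phi$ of $A(\Ks)$ have bounded order.
\end{lemma}
\begin{proof}
Let $\omega_A$ be the Hodge line bundle on $C$ and $a = \deg\omega_A$. For a place $w$, let $\Phi_w$ be the intersection of $\Phi$ with the formal group at $w$. Its order is a power $p^b$. As in~\cite{Ro20}, we compare degrees of Hodge bundles. For $i < b$, the isogeny $A/\Phi_w[p^i] \to A/\Phi_w[p^{i+1}]$ is separable. It is not \'etale at $w$, because it kills a nonzero point of the formal group. So it strictly lowers the degree of the Hodge bundle. These degrees are nonnegative~\cite[V.2]{FC}, whence $b \leq a$.

If $\sigma$ lies in the inertia group at $w$, then $(\sigma-1)^2$ maps $A(\Kb)$ into the formal group. Indeed, in the Raynaud uniformization $\sigma$ acts trivially both on valuations and on reductions. Thus $p^a(\sigma-1)^2$ kills $\Phi$. Let $n$ be the least positive integer such that $|\Phi|$ divides $p^an^2$. Since $\sigma$ acts on $\Phi$ by a scalar, it acts trivially on the subgroup of order $n$. This subgroup is therefore rational over the maximal unramified abelian extension of $K$, which is finite over $\kb K$. By the Lang-N\'eron theorem $A$ has finite torsion over that field. So $n$ is bounded, and so is $|\Phi|$.
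\end{proof}

The next proof is Kummer theory in the style of~\cite{Ri}, with a weight argument as in~\cite{Se} taking the place of homotheties.

\begin{lemma} \label{lem:kummer}
There is a constant $c$ with the following property. For $P \in \Gamma \cap A(\Ks)$, the order $N$ of $P$ modulo $A(K) + A(\Ks)_{\mathrm{tors}}$ satisfies $N^2 \leq c\,d(P)$.
\end{lemma}
\begin{proof}
For a prime $\ell$, possibly equal to $p$, put $T = A(\Ks)[\ell^\infty]$ and $G = \Gal(K(T)/K)$. We first show that a single integer $c_1 > 0$ kills $H^1(G,T)$ for all $\ell$.

Fix a place of good reduction at which the $p$-rank does not drop, and let $\alpha_i$ be the roots of its Weil polynomial. Comparing absolute values, we see that no $\alpha_i$ is a ratio of two roots. Let $V$ be the rational Tate module of $T$. The compact $\ell$-adic Lie group $G$ has Lie algebra $\mathfrak g \subseteq \End(V)$. The eigenvalues of Frobenius on $V$ are among the $\alpha_i$, so it does not have the eigenvalue $1$ on $\Hom(\mathfrak g,V)$. By Lazard~\cite[V.2.4.10]{Lz}, $H^1(G,V)$ embeds in $H^1(\mathfrak g,V)^G$, and therefore vanishes. The cohomology of $G$ in a finitely generated $\ZZ_\ell$-module is finitely generated. It follows that $H^1(G,T)$ is finite.

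For large $\ell$ it suffices to show that $H^1(G,A[\ell]) = 0$. Let $G_1$ be the kernel of the action on $A[\ell]$. For large $\ell$ this action is semisimple~\cite{Za}, so $H^1(G/G_1,A[\ell]) = 0$ by~\cite[Theorem E]{No}. The congruence filtration of $G_1$ has graded pieces inside $\End(A[\ell])$. For large $\ell$, Frobenius has no common eigenvalue on $\End(A[\ell])$ and $A[\ell]$, so $\Hom_G(G_1,A[\ell]) = 0$. Inflation-restriction gives the vanishing, and hence the existence of $c_1$.

Now fix $\ell$, and let $P'$ be a prime-to-$\ell$ multiple of $P$ having an $\ell$-power multiple in $A(K)$. The map $\sigma \mapsto \sigma P' - P'$ is a $G_K$-equivariant homomorphism from $G_{K(T)}$ to $T$. Let $\Xi$ be its image. Since $G_{K(T)}$ is normal in $G_K$, the order of $\Xi$ divides $d(P')$, which divides $d(P)$. Let $\ell^b \geq \ell^{b'}$ be the two largest invariant factors of $\Xi$, allowing the value $1$. Then $\ell^{b'}\Xi$ is cyclic and $G_K$-stable of order $\ell^{b-b'}$. By Lemma~\ref{lem:cyclic}, $\ell^{2b}$ divides $c_2\,d(P)$ for an integer $c_2 > 0$ independent of $\ell$ and $P$. The point $\ell^bP'$ is defined over $K(T)$, and so gives a class in $H^1(G,T)$. Hence $c_1\ell^bP' \in A(K) + T$, and the $\ell$-part of $N$ divides $c_1\ell^b$. As this holds for all $\ell$, we find that $N^2$ divides $c_1^2c_2\,d(P)$.
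\end{proof}

\begin{prop} \label{prop:origin}
For every $\epsilon > 0$ there is an $M$ such that $(\lambda - M)^+[P] \leq \epsilon\,\hh(P)$ for all nonzero $P \in \Gamma$.
\end{prop}
\begin{proof}
Take $M$ and $e$ from Lemma~\ref{lem:near}. Replacing $K$ by $K^{1/p^e}$ changes neither $\Gamma$ nor the Galois orbits, so we may assume that $e = 0$. Conjugate points of $\Gamma$ differ by torsion, so each orbit has at most one point in $U_M$. It therefore suffices to show, after increasing $M$, that $\lambda(P) \leq \epsilon\,d(P)\hh(P)$ for nonzero $P \in \Gamma \cap U_M$.

Such a point lies in $A(K_v)$, whose torsion subgroup has finite order $b$. With $N$ as in Lemma~\ref{lem:kummer}, it follows that $Q = bNP$ is a nonzero point of $A(K)$. Also $\lambda(Q) \geq \lambda(P) \geq M$. For large $M$, Lemma~\ref{lem:rational} gives
$$\lambda(P) \leq \lambda(Q) \leq \frac{\epsilon}{b^2c}\,\hh(Q) = \frac{\epsilon N^2}{c}\,\hh(P) \leq \epsilon\,d(P)\hh(P). $$
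\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}(b)]
Return to $A = A_0 \times A_1$. By the proof of part (a), and after enlarging $K$, we may assume that $Z = X_0 \times (y + B)$, with $X_0$ defined over $k$ and with $y$ and $B$ defined over $K$. We may also assume that there is a $K$-isogeny $\psi: A_1/B \to \prod B_i$ with each $B_i$ geometrically simple.

Let $P = (P_0,P_1) \in \Gamma$ lie outside $Z$. If $P_0 \notin X_0$, then the conjugates of the constant point $P_0$ do not reduce into $X_0$, so $\lambda_{Z,v}$ is bounded on the orbit of $P$, uniformly in $P$. Otherwise the image of $P_1 - y$ in $A_1/B$ is nonzero. If it lies in the finite kernel of $\psi$, then $\lambda_{Z,v}$ is again uniformly bounded. If not, it has a nonzero image $P'$ in some $B_i$. This point lies in the division group of $B_i(K)$, its height is $O(1 + \hh(P))$, and $\lambda_{Z,v}(\sigma P) \leq \lambda(\sigma P') + O(1)$ for all $\sigma \in G_K$. Proposition~\ref{prop:origin} for $B_i$ completes the proof.
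\end{proof}

\section{Proof of Theorem~\ref{thm:main}} \label{sec:main}

We may assume that $D$ is reduced and that its geometric components are defined over $K$. Dividing by the largest abelian subvariety stabilizing $D$, and enlarging $K$ and $S$, we may assume that $D$ is ample. Let $g = \dim A$, and let $L$ be a symmetric very ample line bundle defining $\hh$. Write $|\cdot|$ for the norm $\hh^{1/2}$ on $A(\Kb) \otimes \RR$.

On any model, let $\CF$ be the pullback of a $\QQ$-divisor of degree one on $C$. A $\QQ$-Cartier divisor $\CN$ has the height function $h_{\CN}(P) = (\CN \cdot \overline P)/(\CF \cdot \overline P)$, where $\overline P$ is the closure of $P$. We will use the following fact twice.
\begin{enumerate}
\item[($*$)] Let $\CX$ be the closure of a geometrically irreducible subvariety $X$ of dimension $r$. If $h_{\CN} \geq 0$ on a dense open subset of $X(\Kb)$, then $\CN \cdot \CN_1 \cdots \CN_r \cdot \CX \geq 0$ for all nef $\CN_1,\dots,\CN_r$.
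\end{enumerate}
Indeed, by continuity we may take the $\CN_i$ very ample. By Bertini's theorem over $\kb$, their product on $\CX$ is then represented by an irreducible horizontal curve meeting the given open set.

Blow up the closure of $D$ in our model, so that it becomes an effective Cartier divisor $\CD$, with $h_{\CD}(P) = \sum_v \lambda_{D,v}[P]$. Choose $(D,S)$-integral points $P_n \in \Gamma$ such that each proper closed subset contains only finitely many of them. Only the places in $S$ contribute to $h_{\CD}(P_n)$. Since $D$ is ample, Theorem~\ref{thm:approx}(b) shows that $\hh(P_n)$ is bounded. Passing to a subsequence, we may assume that $P_n$ converges to a vector $\beta$ in the finite-dimensional space $\Gamma \otimes \RR = \Gamma_1 \otimes \RR$.

The next lemma is a form of Yuan's variational argument~\cite{Yu}.

\begin{lemma} \label{lem:small}
Let $X$ be a component of $D$. For every $\delta > 0$, the points $x \in X(\Kb)$ with $|x - \beta|^2 < \delta$ are Zariski dense in $X$.
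\end{lemma}
\begin{proof}
If not, there is a rational $\delta > 0$ with $|x - \beta|^2 \geq 3\delta$ on a dense open subset of $X$. Put $\kappa = \delta\,(L^{g-1} \cdot X)/(L^g)$. By Theorem~\ref{thm:approx}(b) there is a positive integer $m$ with
$$\sum_{v \in S} (\lambda_{D,v} - m\deg v)^+[P_n] \leq \kappa/2 \quad \text{for all } n.$$
Blow up the intersection of $\CD$ with the pullback of the divisor $m\sum_{v \in S} v$. Call the new model $\CA'$, and let $\CD'$ be the pullback of $\CD$ minus the exceptional divisor. Then $\CD'$ is effective with generic fiber $D$, and the sum above is $h_{\CD'}(P_n)$. Write $\CD' - \kappa\CF = \CM_1 - \CM_2$ with $\CM_1$ and $\CM_2$ ample.

Fix a nef extension $\CL$ of $L$ to some model. For each $N \geq 1$ choose $Q_N \in A(K)$, in such a way that $\beta_N = Q_N/N$ tends to $\beta$. On a model dominating $\CA'$, let $\CL_N$ be $N^{-2}$ times the pullback of $\CL$ under $x \mapsto Nx - Q_N$. Then $\CL_N$ is nef, its generic fiber is numerically equivalent to $L$, and
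$$h_{\CL_N}(x) = |x - \beta_N|^2 + O(N^{-2})$$
uniformly in $x$. For large $N$, we can apply ($*$) to $\CL_N - 2\delta\CF$ on the closure $\CX$ of $X$. This gives
$$\CL_N^g \cdot (\CD' - \kappa\CF) \geq \CL_N^g \cdot \CX - \kappa (L^g) \geq \delta\,(L^{g-1} \cdot X).$$
There is also an ample $\CH$ on $\CA'$ with $h_{\CL_N} \leq h_{\CH}$ for all $N$. By ($*$) on the whole model, replacing a factor $\CL_N$ by $\CH$ cannot decrease a product of nef classes. So all intersection numbers formed from $\CL_N$, $\CM_1$ and $\CM_2$ are bounded independently of $N$. For rational $0 < \epsilon < 1$ we therefore have
\begin{align*}
(\CL_N + \epsilon\CM_1)^{g+1} - (g+1)(\CL_N + \epsilon\CM_1)^g \cdot \epsilon\CM_2 \qquad&\\
\geq (g+1)\,\epsilon\,\delta\,(L^{g-1} \cdot X) - O(\epsilon^2)&,
\end{align*}
uniformly for large $N$. Fix $\epsilon$ making the right side positive. Siu's criterion~\cite[Theorem 2.2.15]{La}, whose proof is valid in any characteristic, then says that $\CL_N + \epsilon(\CD' - \kappa\CF)$ is big. Its height is thus nonnegative outside a proper closed subset. Evaluating at $P_n$ and letting $n \to \infty$, we get
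$$|\beta - \beta_N|^2 + O(N^{-2}) \geq \epsilon\kappa/2,$$
which fails for large $N$.
\end{proof}

To remove $\beta$ we use Zhang's difference map~\cite{Zh}. For a subvariety $Y$, let $\Delta_r(Y)$ be the set of tuples $(y_1 - y_0,\dots,y_r - y_0)$ with all $y_i \in Y$. Let $X$ be a component of $D$, with projections $X_0 \subseteq A_0$ and $X_1 \subseteq A_1$. By Lemma~\ref{lem:small} and Theorem~\ref{thm:XY}, both $X_0$ and $\Delta_r(X)$ are special. Thus $X_0$ is defined over $\kb$, we have $\Delta_r(X) = \Delta_r(X_0) \times \Delta_r(X_1)$, and $\Delta_r(X_1)$ is an abelian subvariety. The latter contains $X_1 - X_1$ in each factor. So it equals $B^r$, where $B$ is the abelian subvariety generated by $X_1 - X_1$. Hence
$$(r+1)\dim X \geq \dim \Delta_r(X) \geq r(\dim X_0 + \dim B).$$
On the other hand $X \subseteq X_0 \times (z + B)$ for any $z \in X_1(\Kb)$. Taking $r$ large, we see that this inclusion is an equality. By Lemma~\ref{lem:small} again, $z$ and $\beta$ have the same image in $(A_1/B)(\Kb) \otimes \RR$.

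Let $B_i$ and $z_i$ be the data attached in this way to the components of $D$. Since $D$ is ample, $\bigcap B_i$ is finite. So the map
$$\Gamma_1 \otimes \QQ \to \prod_i (A_1/B_i)(\Kb) \otimes \QQ$$
is injective. Its real extension sends $\beta$ to a rational vector, and therefore $\beta \in \Gamma_1 \otimes \QQ$. As $\Gamma_1$ is divisible, $\beta$ is the class of a point $y \in \Gamma_1$. Each $z_i - y$ is torsion modulo $B_i$, so every component of $D - y$ is special. This proves Theorem~\ref{thm:main}. \qed

\begin{rem} \label{rem:sharp}
The conclusion cannot be improved. Suppose that the components of $D - y$ are special, so that each is of the form $X_0 \times A_1$ or $A_0 \times (\xi + B)$. Let $a \in A_0(\kb)$ avoid each $X_0$, and let $\zeta \in A_1(\Kb)$ have large prime order and avoid each $B$. Reduction at a good place is injective on prime-to-$p$ torsion. So the points $y + (a,\zeta)$, which are Zariski dense, are all $(D,S)$-integral for a single $S$.
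\end{rem}

\end{document}
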